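\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bC}{\mathbb C}
\newcommand{\bD}{\mathbb D}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\fp}{\mathfrak p}
\newcommand{\Xv}{\check X}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\codim}{codim}

\title{Potential functions on Grassmannians\\ and disks through Schubert varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
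\maketitle

\begin{abstract}
Let $L$ be a closed exact spin Lagrangian with vanishing Maslov class in the complement of the standard anti-canonical divisor of $\Gr(k,n)$. We show that the generating functions of holomorphic disks bounded by $L$ and passing through Schubert varieties satisfy the Pl\"ucker relations. They embed the space of rank one local systems on $L$ as an open subset of the Marsh--Rietsch mirror, and the Landau--Ginzburg potential restricts to the potential function of $L$. For $\Gr(2,n)$, the charts found by Nohara and Ueda are the only ones that occur.
\end{abstract}

\section{Introduction}

Counting rational curves deforms Schubert calculus on a Grassmannian, and mirror symmetry encodes the deformed calculus in one function on an affine variety. Let $X=\Gr(k,n)$, of dimension $N=k(n-k)>0$. We represent its points by $k\times n$ matrices with columns $v_1,\dots,v_n$, and write $P_I$ for the Pl\"ucker coordinates. Indices lie in $\{1,\dots,n\}$ and are read modulo $n$. When $i\in I$ and $i+1\notin I$, let $s_iI$ be obtained from $I$ by replacing $i$ with $i+1$. Put
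\[
 I_i=\{i-k+1,\dots,i\},\quad D_i=\{P_{I_i}=0\},\quad D=\sum_{i=1}^nD_i,\quad U=X\setminus D.
\]
The mirror of Marsh and Rietsch \cite{MR} is a second copy $\Xv$ of $U$, with Pl\"ucker coordinates $p_I$, together with the function
\begin{equation}
 W=\sum_{i=1}^nq^{\delta_{in}}\frac{p_{s_iI_i}}{p_{I_i}}.
\end{equation}
In the Jacobi ring of $W$, the function $p_I/p_{I_k}$ represents the class of the Schubert variety $X_I$.

One expects $W$ to count holomorphic disks bounded by Lagrangian tori in $U$ \cite{Aur}. Nohara and Ueda \cite[Theorem 1.1]{NU2} confirm this for the fibers of the integrable system $\Psi_\Gamma$ on $\Gr(2,n)$ attached to a triangulation $\Gamma$ of an $n$-gon. Their potential function $W_\Gamma$ is the restriction of $W$ to the cluster torus $U_\Gamma\subset\Xv$. Hong, Kim and Lau \cite{HKL} add charts coming from immersed Lagrangians, and Yu and Yuan \cite{YY} treat $\Gr(2,4)$ by family Floer theory.

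For general $k$, Castronovo \cite{Cas1,Cas2} obtains the analogous statement for the Gelfand--Cetlin torus, and for those tori attached to Pl\"ucker clusters whose toric degenerations have small resolutions, building on \cite{NNU}. Further tori are constructed in \cite{CKKP}, and Johnston \cite{Joh} recovers $W$ from logarithmic Gromov--Witten theory. The Floer-theoretic computations just listed concern particular Lagrangians. Our aim is to construct the embedding into $\Xv$ directly from holomorphic disks, for a Lagrangian which need not come from an integrable system, a degeneration or a cluster.

Fix any K\"ahler form $\omega$ on $X$. Throughout, $L\subset U$ is a closed connected Lagrangian submanifold with an orientation and a spin structure. We call $L$
\begin{itemize}
\item \emph{graded} if the Maslov index satisfies $\mu(\beta)=2\,\beta\cdot D$ for all $\beta\in H_2(X,L)$, that is, if the Maslov class of $L$ vanishes for the volume form with simple poles along $D$;
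\item \emph{exact} if $\omega$ vanishes on $H_2(U,L)$;
\item \emph{unobstructed} if it bounds no non-constant $J_0$-holomorphic disk in $U$, for a given tame almost complex structure $J_0$ on $X$ which is standard near $D$.
\end{itemize}
A graded Lagrangian which is monotone in $X$ is exact, and an exact Lagrangian is unobstructed for every $J_0$.

Let $n_\beta$ be the number of disks of Maslov index two in the class $\beta$ whose boundary passes through a generic point of $L$. Let $n_\beta(X_I)$ be the number of parametrized disks $u$ in the class $\beta$ such that $u(1)$ is this point and $u(0)\in X_I$. With monomials $y^\gamma$ indexed by $H=H_1(L;\bZ)/\text{torsion}$, we set
\begin{equation}\label{eq:def}
 W_L=\sum_{\mu(\beta)=2}n_\beta\,q^{\beta\cdot D_n}y^{\partial\beta},\qquad
 \fp_I=\sum_{\mu(\beta)=2\codim X_I}n_\beta(X_I)\,y^{\partial\beta}.
\end{equation}
Thus $W_L$ is the potential function of $L$. Our main result is this.

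\begin{theorem}\label{th:main}
Let $L\subset\Gr(k,n)\setminus D$ be graded and exact. Then $L$ has the integral cohomology ring of an $N$-torus, and the Laurent polynomials $\fp_I$ are the Pl\"ucker coordinates of an open embedding
\[
 \iota_L\colon H^1(L;\bC^\times)\cong(\bC^\times)^N\hookrightarrow\Xv
\]
such that $\iota_L^*W=W_L$.
\end{theorem}

In particular, the potential functions of any two such Lagrangians $L$, $L'$ are related by the birational map $\iota_{L'}^{-1}\circ\iota_L$. Proposition \ref{pr:wall} shows that this is the only gluing of the two charts which Floer cohomology allows.

The fibers of a Lagrangian fibration are usually not exact. The next theorem applies to all graded fibers away from the walls. The sums \eqref{eq:def} now lie in a Novikov completion $R$ of $\bZ[H]$.

\begin{theorem}\label{th:main2}
Let $L$ be graded and unobstructed. Then $L$ has the integral cohomology ring of an $N$-torus, the $\fp_I\in R$ satisfy the Pl\"ucker relations, each $\fp_{I_i}$ is invertible, and
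\[
 W_L=\sum_{i=1}^nq^{\delta_{in}}\frac{\fp_{s_iI_i}}{\fp_{I_i}}.
\]
\end{theorem}

Theorem \ref{th:main} also gives a converse to the theorem of Nohara and Ueda.

\begin{corollary}\label{cr:cluster}
Let $L$ be graded and exact. If $(k-2)(n-k-2)\le4$, then the image of $\iota_L$ is a cluster torus. For $k=2$ it is $U_\Gamma$ for a unique triangulation $\Gamma$, and $W_L=W_\Gamma$ up to a monomial change of variables. Every $\Gamma$ arises, for a suitable $\omega$, from a torus symplectomorphic in $X$ to the monotone fiber of $\Psi_\Gamma$.
\end{corollary}

\begin{remark}
Some condition relating $L$ to $D$ is necessary. The potential function of the Chekanov torus in $\Gr(2,3)=\bP^2$ has four monomials \cite{Aur}, whereas $\Xv$ is a torus on which $W$ has three. Unobstructedness cannot be dropped either, since $S^1\times S^2$ embeds in $\bC^3$ with vanishing Maslov class \cite{EEMS}.

We do not prove that the image of $\iota_L$ is a cluster torus when $(k-2)(n-k-2)>4$. Nor do we classify Lagrangians up to Hamiltonian isotopy; such a classification of monotone tori in $\bP^2$ is announced in \cite{AH}.
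\end{remark}

\begin{remark}
Hu and Shende \cite{HS} prove homological mirror symmetry for a class of cluster varieties containing $U$, and Kartal \cite{Kar} obtains torus charts from homological mirror symmetry under a cohomological assumption. From this viewpoint the existence of an abstract chart for exact $L$ is to be expected. We use neither result. Our argument identifies the coordinates of the chart and the potential function, and Theorem \ref{th:main2} does not require exactness.
\end{remark}

The proofs rest on a Chevalley formula for the $\fp_I$ which holds before passing to the Jacobi ring. It realizes the action of $\mathfrak{sl}_n$ on $H^*(X)\cong\bigwedge^k\bC^n$, familiar from the geometric Satake correspondence, by vector fields counting disks of Maslov index two.

Section 2 contains a local computation, Section 3 defines the disk counts, and Section 4 proves the Chevalley formula. We prove Theorem \ref{th:main2} in Section 5, Theorem \ref{th:main} in Section 6, and Corollary \ref{cr:cluster} in Section 7. Section 8 deals with wall-crossing.

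\section{Holomorphic maps through Schubert cells}

The Schubert cell $C_I$ (resp.\ the Schubert variety $X_I$) is the locus where the rank of $v_1,\dots,v_j$ is equal to (resp.\ at most) $\#(I\cap[1,j])$ for all $j$. Put
\[
 m_j(I)=\min(j,k)-\#(I\cap[1,j]),
\]
so that $m_0(I)=m_n(I)=0$ and $\codim X_I=\sum_jm_j(I)$. The variety $X_I$ is the union of the cells $C_{I'}$ with $m_j(I')\ge m_j(I)$ for all $j$. One has $m_j(I')=m_j(I)+\delta_{ij}$ for all $j$ exactly when $i<n$ and $I'=s_iI$. In this case, if $g_t$ is the column operation $v_i\mapsto v_i+tv_{i+1}$, echelon forms show that
\begin{equation}\label{eq:chart}
 \bC\times C_{s_iI}\longrightarrow X_I\cap\{P_{s_iI}\ne0\},\qquad(t,x)\longmapsto g_tx
\end{equation}
is an isomorphism, which takes $\{t\ne0\}$ into $C_I$.

Let $B$ be an open disk centered at $z=0$, which we shrink when necessary. Consider a holomorphic map $u\colon B\to X$ with $u(0)\in C_I$ and $u(B)\not\subset D$. Near $0$ we may take $(v_a)_{a\in I}$ to be the standard basis, and then
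\begin{equation}\label{eq:normal}
 v_l=\sum_{a\in I,\ a<l}f_{al}(z)v_a+z\sum_{a\in I,\ a>l}f_{al}(z)v_a\qquad(l\notin I)
\end{equation}
with holomorphic $f_{al}$. Let $\tilde u$ be the map obtained by erasing the factor $z$. Then
\begin{equation}\label{eq:order}
 P_{I_j}(u)=z^{m_j(I)}P_{I_j}(\tilde u).
\end{equation}
Indeed, $\pm P_{I_j}$ is the minor with rows $I\setminus I_j$ and columns $I_j\setminus I$. If $j\ge k$, the factor $z$ occurs exactly in its $m_j(I)$ rows with $a>j$. If $j<k$, it occurs exactly in its $m_j(I)$ columns with $l\le j$. It follows that
\begin{equation}\label{eq:bound}
 u(0)\in X_I\ \Longrightarrow\ u^*D_j\ge m_j(I)[0]\quad\text{for all }j.
\end{equation}

We say that $u$ has \emph{type $I$} if $u(0)\in C_I$ and $u^*D_j=m_j(I)[0]$ for all $j$. It has \emph{type $(I,i)$} if $u(0)\in C_I$ and
\[
 u^*D_j=m_j(I)[0]+\delta_{ij}[\zeta]\quad\text{for all }j
\]
for some point $\zeta=\zeta(u)$, possibly $0$.

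On $D_i^\circ=D_i\setminus\bigcup_{j\ne i}D_j$ there is a relation $\sum_{l\in I_i}c_lv_l=0$, unique up to scale. Both $c_i$ and $c_{i-k+1}$ are non-zero, because $P_{I_{i-1}}P_{I_{i+1}}\ne0$. Hence
\[
 \eta_i=P_{s_iI_i}/P_{I_{i+1}}=\pm c_i/c_{i-k+1}
\]
is an invertible function on $D_i^\circ$. For $u$ of type $(I,i)$ with $\zeta\ne0$, define
\begin{equation}\label{eq:phi}
 \phi(u)=\frac{\zeta^\epsilon}{\eta_i(u(\zeta))},\qquad\epsilon=m_{i-1}(I)-m_i(I)+\delta_{ik}.
\end{equation}
Equivalently, $\epsilon=[i\in I]-[i<k]$, where a bracket is $1$ if the condition holds and $0$ otherwise.

For $i=n$ we define $g_t$ by $v_n\mapsto v_n+tz^{-1}v_1$. Meromorphic maps to $X$ are always extended holomorphically over $0$, and spaces of maps carry the topology of locally uniform convergence.

\begin{lemma}\label{lm:local}
Fix $I$ and $i$.
\begin{enumerate}
\item The function $\phi$ extends continuously and without zeros to all maps of type $(I,i)$.
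\item Let $u'$ vary near a given map, among maps of type $s_iI$, and let $t\ne0$ be small. Then $g_tu'$ has type $(I,i)$, and $\phi(g_tu')/t$ extends continuously to $t=0$ with non-zero values. If $I=I_i$, the same holds for $\zeta(g_tu')/t$.
\item Let $u_\nu$ be maps of type $(I,i)$ with $\zeta(u_\nu)\to0$, converging on $B\setminus\{0\}$ to a holomorphic map $u\colon B\to X$ with $u(B)\not\subset D$. Then either $u$ has type $(I,i)$ and $u_\nu\to u$ on $B$, or the following holds: $s_iI$ is defined, $u$ has type $s_iI$, and $u_\nu=g_{t_\nu}u'_\nu$ for large $\nu$, where $t_\nu\to0$ and the $u'_\nu$ have type $s_iI$ and converge to $u$ on $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first reduce to $i=k$, using the shift
\[
 \sigma(v_1,\dots,v_n)=(v_2,\dots,v_n,z^{-1}v_1)
\]
known from quantum Schubert calculus \cite{Bel}. It preserves the form \eqref{eq:normal} and merely relabels the $f_{al}$. It therefore takes maps of type $I$ or $(I,i)$ homeomorphically to maps of type $I-1$ or $(I-1,i-1)$. It preserves $\zeta$ and convergence away from $0$, and it intertwines the operations $g_t$ for $i$ and $i-1$. It replaces $c_1$ with $\zeta c_1$, and so multiplies $\eta_i(u(\zeta))$ by $\pm\zeta^{\delta_{i1}-\delta_{ik}}$, while $\epsilon$ increases by $\delta_{i1}-\delta_{ik}$. Thus $\phi$ is preserved up to a fixed sign. We may assume that $i=k$, so that $\epsilon=[k\in I]$.

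(1) Only a neighborhood of $\zeta=0$ needs attention. By \eqref{eq:order} we have $\tilde u(\zeta)\in D_k^\circ$, even when $\zeta=0$. Let $(c_1,\dots,c_k)$ be the relation at $\tilde u(\zeta)$. By \eqref{eq:normal}, the relation at $u(\zeta)$ has the same coefficients $c_l$ for $l\notin I$. For $a\in I\cap[1,k]$ its coefficient is
\[
 -\sum_{l\notin I,\ a<l\le k}c_lf_{al}(\zeta)-\zeta\sum_{l\notin I,\ l<a}c_lf_{al}(\zeta),
\]
and $c_a$ is the same expression without the factor $\zeta$. So $c_1$ is unchanged and $c_k$ is multiplied by $\zeta^\epsilon$. (If $k=1$, then $\tilde u(\zeta)\in D_1$ forces $1\notin I$.) Hence $\phi(u)=1/\eta_k(\tilde u(\zeta))$, which gives the extension.

(2) Put $u=g_tu'$. Then $u(0)\in C_I$ by \eqref{eq:chart}. The operation $g_t$ fixes $P_{s_kI_k}$ and all $P_{I_j}$ with $j\ne k$, and
\[
 P_{I_k}(u)=P_{I_k}(u')+tP_{s_kI_k}(u').
\]
By Rouch\'e's theorem and \eqref{eq:bound}, $u$ has type $(I,k)$ and $\zeta\to0$ as $t\to0$. Since $m_k(s_kI)-m_{k+1}(s_kI)=1$, we can write $P_{I_k}(u')/P_{I_{k+1}}(u')=z\,e(z)$ with $e$ nowhere zero. If $\zeta\ne0$, evaluation at $\zeta$ gives $t\eta_k(u(\zeta))=-\zeta e(\zeta)$, so that
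\[
 \phi(u)=-t/e(\zeta).
\]
The formula extends to $\zeta=0$ by continuity, since replacing $\tilde u(z)$ with $\tilde u(z-\delta)$ moves $\zeta$ to $\delta$. If $I=I_k$, then $P_{s_kI_k}/P_{I_{k+1}}$ is invertible near $u'(0)$, so $\zeta$ and $\phi$ differ by an invertible factor.

(3) Since $k\ne n$, the maps $u_\nu$ take values in $X\setminus D_n\cong\bC^N$. So does $u$ away from $0$, by Hurwitz's theorem. The maximum principle gives convergence on $B$. Hence $u(0)\in X_I$ and $u^*D_j=(m_j(I)+\delta_{jk})[0]$. By \eqref{eq:bound}, the point $u(0)$ lies in $C_I$ or in $C_{s_kI}$. In the second case we apply \eqref{eq:chart} to $u_\nu(0)$.
\end{proof}

\section{Potential functions}

From now on $L$ is graded and unobstructed. A class $\beta\in H_2(X,L)$ is determined up to torsion by $\partial\beta\in H$ and $\beta\cdot D_n$. For $\gamma\in H$, let $\omega(\gamma)$ be the area of a lift with $\beta\cdot D_n=0$. Let $R$ be the ring of series $\sum c_\gamma y^\gamma$ with integer coefficients which have finitely many terms with $\omega(\gamma)\le E$ for each $E$. It is an integral domain. The usual weights in the potential function are recovered by substituting $T^{\omega(\gamma)}\operatorname{hol}(\gamma)$ for $y^\gamma$ and $T^{\omega(\text{line})}$ for $q$.

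If $L$ is exact, the exact sequence
\[
 H_2(U,L)\to H_2(X,L)\to H_2(X,U)\cong\bZ^n
\]
shows that $\omega(\beta)$ depends only on the numbers $\beta\cdot D_j$. All sums below are then finite by Gromov compactness, and we take $R=\bZ[H]$ instead.

Choose a relatively compact neighborhood $V\subset U$ of $L$ outside which $J_0$ is standard. All almost complex structures will be tame and standard outside $V$. We use one such structure $J$, and a family $(J_z)$ parametrized by the closed unit disk $\bD$ which is standard for $|z|\le1/2$ and equal to $J$ for $|z|=1$. We have the following positivity properties.
\begin{itemize}
\item A disk with boundary on $L$ meets each $D_j$ in finitely many points, with positive multiplicities.
\item A non-constant sphere has positive degree, and hence positive intersection number with every $D_j$.
\item A non-constant $J$-holomorphic disk meets $D$.
\end{itemize}
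The last property is automatic when $L$ is exact. In general, Gromov compactness shows that it holds up to any given area for all $J$ in a neighborhood of $J_0$. Each coefficient of the series in this section and the next involves only disks of bounded area, and we compute it with $J$ in a small connected neighborhood of this kind.

A $J$-holomorphic disk of Maslov index two has minimal index, and is therefore simple \cite{Laz}. A non-constant $(J_z)$-holomorphic disk has non-zero derivative at interior points near $\partial\bD$ which are mapped to $V$. So the usual arguments \cite[Chapter 3]{MS} apply. For generic $J$, $x\in L$ and $(J_z)$, the moduli spaces below are regular, and the constraints imposed at distinct points of the domain are transverse.

The spin structure orients the spaces of parametrized disks, in such a way that the constant disks form $L$ with its orientation. Interior constraints are co-oriented by the complex structure. The construction \cite[Chapter 8]{FOOO} pinches off the interior of the disk to a sphere, on which everything is complex linear. It is compatible with gluing two disks at a boundary point. It is also compatible with passing to a subsheaf of finite colength at an interior point, the quotient having its complex orientation.

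Let $\cN_i(\gamma)$ be the space of $J$-holomorphic maps $b\colon(\bD,\partial\bD)\to(X,L)$ of Maslov index two and boundary class $\gamma$ with $b(0)\in D_i$. It is a closed oriented $N$-manifold, since there is no room for bubbling. Write $\ev$ for evaluation at $1$, and let $n_{i,\gamma}$ be the degree of $\ev\colon\cN_i(\gamma)\to L$. A disk of index two meets $D$ exactly once. So $b(0)\in D_i^\circ$, and these spaces together form the moduli space of disks of index two with one boundary marked point. Thus
\begin{equation}\label{eq:Wi}
 W_L=\sum_{i=1}^nq^{\delta_{in}}W_i,\qquad W_i=\sum_\gamma n_{i,\gamma}y^\gamma .
\end{equation}

Let $\cM_I(\gamma)$ be the space of $(J_z)$-holomorphic disks $u$ of Maslov index $2\codim X_I$ and boundary class $\gamma$ with $u(0)\in X_I$. We omit $\gamma$ to denote the union over all classes.

\begin{lemma}\label{lm:compact}
The space $\cM_I(\gamma)$ consists of maps of type $I$, and is a closed oriented $N$-manifold.
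\end{lemma}

\begin{proof}
We have $u\cdot D=\sum_jm_j(I)$, so \eqref{eq:bound} forces type $I$. In particular $u(0)$ lies in the smooth locus $C_I$. Since $u\cdot D_n=0$, a Gromov limit contains no non-constant sphere. Its principal component therefore sends $0$ to $X_I$, and by \eqref{eq:bound} it carries the whole intersection number with $D$. Hence there is no disk bubble either.
\end{proof}

The precise meaning of \eqref{eq:def} is
\[
 \fp_I=\sum_\gamma\deg\bigl(\ev\colon\cM_I(\gamma)\to L\bigr)\,y^\gamma\in R.
\]
The same compactness arguments in one-parameter families show that different choices give bordant moduli spaces. So $W_i$ and $\fp_I$ depend only on $L$ and $J_0$, and only on $L$ in the exact case. For $I=I_k$ there is no constraint at $0$, and we may deform $(J_z)$ to the constant family $J$. Only constant disks remain, so that
\begin{equation}\label{eq:one}
 \fp_{I_k}=1.
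\end{equation}

\section{Chevalley formula for disks}

We regard $\xi\in\Hom(H,R)$ as the derivation $y^\gamma\mapsto\xi(\gamma)y^\gamma$ of $R$. These derivations are closed under commutators. Define $a_i\in\Hom(H,\bZ)$ by
\[
 a_i(\partial\beta)=\beta\cdot D_{i-1}-\beta\cdot D_i.
\]
For a generic loop $c\colon S^1\to L$, the fiber product $S^1\times_L\cN_i(\gamma)$ is a closed oriented $1$-manifold of degree $n_{i,\gamma}$ over $S^1$. Let $h_{i,\gamma}(c)$ be the winding number of the function $\eta_i(b(0))$ on it. Then $h_{i,\gamma}$ is the Gysin image of a class in $H^1(\cN_i(\gamma);\bZ)$. It lies in $H^1(L;\bZ)=\Hom(H,\bZ)$, and is invariant under the above bordisms. Put
\[
 \xi_i=\sum_\gamma y^\gamma(n_{i,\gamma}a_i-h_{i,\gamma})\in\Hom(H,R),\qquad\nabla_i=\xi_i+\delta_{ik}W_k .
\]

\begin{proposition}\label{pr:chevalley}
For all $I$ and $i$ one has
\begin{align}
 \nabla_i\fp_I&=\fp_{s_iI},\label{eq:ch1}\\
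 W_i\,\fp_{I_i}&=\fp_{s_iI_i},\label{eq:ch2}
\end{align}
where $\fp_{s_iI}=0$ if $s_iI$ is not defined.
\end{proposition}

\begin{proof}
Fix $\gamma\in H$. Let $\Sigma^\circ$ be the space of $(J_z)$-holomorphic disks of type $(I,i)$ and boundary class $\gamma$ with $u(1)=x$. These disks have Maslov index $2\codim X_I+2$ and a fixed area, and $\Sigma^\circ$ is an oriented surface. We apply the argument principle to the function $\phi$ on it.

\emph{Step 1: limits.} Let $u_\nu\in\Sigma^\circ$ be a Gromov convergent sequence with $\zeta(u_\nu)\to w\in\bD$. Every bubble has positive intersection number with $D$, so bubbles form only at $0$ and $w$. If $w\ne0$, no sphere forms at $0$, because the $u_\nu$ avoid $D_n$ near $0$. No sphere forms at $w$ either, because the intersection number with $D$ near $w$ is $1<n$. Using Lemma \ref{lm:local}(3) for $w=0$, we see that the sequence converges in $\Sigma^\circ$ unless one of the following occurs.
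\begin{itemize}
\item[(a)] We have $w=0$ and $u_\nu=g_{t_\nu}u'_\nu$, where $t_\nu\to0$ and $u'_\nu$ converges to a disk $u'\in\cM_{s_iI}(\gamma)$ with $u'(1)=x$.
\item[(b)] We have $|w|=1$, and the limit consists of $u'\in\cM_I$ and a bubble $b\in\cN_i$ with $u'(w)=b(1)$. In this case $u_\nu(\zeta(u_\nu))\to b(0)$, so that
\begin{equation}\label{eq:limit}
 \phi(u_\nu)\longrightarrow w^\epsilon/\eta_i(b(0)).
\end{equation}
\end{itemize}

\emph{Step 2: the limits} (a). Take any $u'\in\cM_{s_iI}(\gamma)$ with $u'(1)=x$. For small $t$, we look for a map $u'_t$ near $u'$ with $u'_t(0)\in C_{s_iI}$, such that $g_tu'_t$ is $(J_z)$-holomorphic away from $0$, has boundary on $L$, and sends $1$ to $x$. On $|z|\le1/2$ the equation says that $u'_t$ is holomorphic. On $|z|\ge1/2$ the operation $g_t$ is a smooth family of diffeomorphisms. So this is a smooth family of elliptic problems, even for $i=n$, and it is regular of index zero at $t=0$. The implicit function theorem gives a unique solution $u'_t$.

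By Lemma \ref{lm:local}(2), we have $u_t=g_tu'_t\in\Sigma^\circ$ for $t\ne0$. By uniqueness, every sequence as in (a) eventually lies in such a family. Adding the finitely many disks $u'$ to $\Sigma^\circ$ thus gives a surface $\Sigma$, on which $t$ is a local coordinate at $u'$.

The sign of this coordinate is the sign of $u'$ in $\ev^{-1}(x)$. For $i<n$ this follows from \eqref{eq:chart}, where $t$ is a holomorphic equation of $C_{s_iI}$ in $X_I$. For $i=n$, consider the sheaf of sections of $u_t^*TX$ which are tangent to $C_I$ at $0$. Applying $\sigma$ and \eqref{eq:chart}, we see that $g_t$ identifies the corresponding sheaf for $u'_t$ and $C_{s_iI}$ with a subsheaf of colength one in it. The quotient is $\bC\,\partial/\partial t$, so the claim follows from the compatibility of orientations recalled in Section 3.

By Lemma \ref{lm:local}(1) and (2), $\phi$ is continuous on $\Sigma$. It vanishes only at the added points, where it is $t$ times an invertible function. Its signed number of zeros is therefore the coefficient of $y^\gamma$ in $\fp_{s_iI}$.

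\emph{Step 3: the limits} (b). Consider the closed oriented $1$-manifold
\[
 Z=\{(u',w,b)\in\cM_I\times S^1\times\cN_i\mid u'(1)=x,\ u'(w)=b(1),\ \partial u'+\partial b=\gamma\}.
\]
Gluing at a transverse boundary node \cite[Section 4]{BC}, \cite[Chapter 7]{FOOO} attaches $Z\cap\{w\ne1\}$ to $\Sigma$ as a boundary. Near it, $\Sigma$ is the space of disks passing through $C_I$ at $0$ and through $D_i$ at the moving point $\zeta$. It is oriented by the complex orientation of $\zeta$ and the glued orientation of $(u',b)$. Hence the boundary orientation is the fiber product orientation, with $w$ running counterclockwise.

In a limit (b) with $w=1$, the boundary of $b$ passes through $x$. Up to rotation there are finitely many such $b$ of bounded area. So the corresponding values \eqref{eq:limit} form a finite set $S\subset\bC^\times$.

\emph{Step 4: counting zeros.} Remove small disks around the zeros of $\phi$ from the bordered surface $\Sigma\cup(Z\cap\{w\ne1\})$. On what remains, $\phi/|\phi|$ is proper over an arc of the circle which avoids the arguments of $S$. The degree of the boundary over this arc is zero. Hence the number of zeros of $\phi$ is the winding number of $w^\epsilon/\eta_i(b(0))$ on $Z$, which is
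\[
 \sum_{u'\in\cM_I,\ u'(1)=x}\operatorname{sign}(u')\bigl(\epsilon\,n_{i,\gamma-\partial u'}-h_{i,\gamma-\partial u'}(\partial u')\bigr).
\]
Since $\epsilon=a_i(\partial u')+\delta_{ik}$ by \eqref{eq:phi}, this is the coefficient of $y^\gamma$ in $\nabla_i\fp_I$. We have proved \eqref{eq:ch1}.

Now let $I=I_i$. The function $\zeta$ has no zero on $\Sigma^\circ$, because $C_{I_i}\cap D_i=\emptyset$. At the added points it vanishes like $t$, by Lemma \ref{lm:local}(2). Its winding number on $Z$ is the degree of $w$, which is the coefficient of $y^\gamma$ in $W_i\fp_{I_i}$. The same argument with $S=\{1\}$ proves \eqref{eq:ch2}.
\end{proof}

For $k=1$, the proposition gives $\fp_{\{a\}}=W_1\cdots W_{a-1}$ and $W_1\cdots W_n=1$. This is the usual mirror of projective space.

\section{Landau--Ginzburg mirrors}

In this section we prove Theorem \ref{th:main2}. Put $\fp=\sum_I\fp_Ie_I\in\bigwedge^kR^n$, and let $E_{ab}$ be the matrix unit sending $e_b$ to $e_a$.

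\begin{lemma}\label{lm:action}
For every $A\in\mathfrak{sl}_n(\bZ)$ there are $\xi_A\in\Hom(H,R)$ and $f_A\in R$ with $(\xi_A+f_A)\fp=A\fp$. For $a,a'\le k<b,b'$ one has
\begin{equation}\label{eq:dual}
 \xi_{E_{ba}}\,\fp_{(I_k\setminus a')\cup b'}=\pm\delta_{aa'}\delta_{bb'}.
\end{equation}
\end{lemma}

\begin{proof}
If two operators of this form satisfy $\nabla\fp=A\fp$ and $\nabla'\fp=A'\fp$, then $[\nabla,\nabla']\fp=[A',A]\fp$. So the matrices with the required property form a Lie subring. By \eqref{eq:ch1} it contains $E_{12},\dots,E_{n-1,n}$ and $(-1)^{k-1}E_{n1}$, and these generate $\mathfrak{sl}_n(\bZ)$.

For $A=E_{ba}$, the coefficient of $e_{I_k}$ and \eqref{eq:one} give $f_A=0$. The coefficient of $e_{(I_k\setminus a')\cup b'}$ then gives \eqref{eq:dual}.
\end{proof}

Let $\kappa$ be a prime field, and let $K$ be the fraction field of the ring defined like $R$ with coefficients in $\kappa$. The next proof uses derivations of $H^*(L)$ defined by disks, as in Buhovsky's work on Maslov classes of tori \cite{Buh}.

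\begin{lemma}\label{lm:rank}
The linear map $\Hom(H,K)\to\bigwedge^kK^n$, $\xi\mapsto\xi\fp$, has rank $N$. Moreover, $H$ has rank $N$ and $H^*(L;K)=\bigwedge^*\Hom(H,K)$.
\end{lemma}

\begin{proof}
The rank $r$ of the map is at least $N$ by \eqref{eq:dual}. The pull-back of $c\in H^*(L;\kappa)$ under the boundary evaluation $S^1\times\cM_I(\gamma)\to L$ has the form $1\times\ev^*c+\tau\times\lambda(c)$, where $\tau$ is the generator of $H^1(S^1)$. Put $\delta_{I,\gamma}(c)=\ev_!\lambda(c)$. We have
\[
 \lambda(cc')=\lambda(c)\ev^*c'+(-1)^{|c|}\ev^*c\;\lambda(c').
\]
By the projection formula, $\delta_I=\sum_\gamma y^\gamma\delta_{I,\gamma}$ is a derivation of $H^*(L;K)$ of degree $-1$. For $\xi\in\Hom(H,K)\subset H^1(L;K)$ it satisfies $\delta_I(\xi)=\xi\fp_I$.

Taking linear combinations, we find derivations $\delta_1,\dots,\delta_r$ and classes $\alpha_1,\dots,\alpha_r\in\Hom(H,K)$ such that $(\delta_j\alpha_l)$ is the identity matrix. Then $\delta_r\cdots\delta_1(\alpha_1\cdots\alpha_r)=1$. So $\alpha_1\cdots\alpha_r\ne0$, and $r\le\dim L=N$.

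If $c$ is homogeneous of positive degree, then $\alpha_1\cdots\alpha_Nc=0$. Apply $\delta_N\cdots\delta_1$ and expand by the Leibniz rule. One term is $c$, and every other term is divisible by some $\alpha_j$. By induction on the degree, the $\alpha_j$ generate $H^*(L;K)$. Their product is non-zero. Hence they are a basis of $\Hom(H,K)=H^1(L;K)$, and the surjection from the exterior algebra is injective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main2}]
Consider the map from $L$ to the $N$-torus which classifies $\pi_1(L)\to H$. By Lemma \ref{lm:rank} it induces an isomorphism on cohomology over every prime field, and hence over $\bZ$.

Take $\kappa=\bQ$, and consider the $SL_n$-orbit of $[\fp]\in\bP(\bigwedge^k\overline K{}^n)$. Its tangent space is spanned by the vectors $A\fp$ modulo $\fp$. By Lemmas \ref{lm:action} and \ref{lm:rank}, its dimension is at most $N$. The closure of the orbit contains the unique closed orbit $\Gr(k,n)$, which has dimension $N$. So the two orbits coincide, and $\fp$ satisfies the Pl\"ucker relations.

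Finally, $s_jI_i$ is defined only for $j=i$. By \eqref{eq:ch1} and \eqref{eq:ch2}, the ideal $R\,\fp_{I_i}$ is therefore stable under every $\nabla_j$. Since $I_{i+1}=s_{i-k+1}\cdots s_{i-1}s_iI_i$, it contains $\fp_{I_{i+1}},\fp_{I_{i+2}},\dots$, and in particular $\fp_{I_k}=1$. Thus $\fp_{I_i}$ is invertible. The formula for $W_L$ follows from \eqref{eq:Wi} and \eqref{eq:ch2}.
\end{proof}

\section{Torus charts}

Assume that $L$ is exact, so that $R=\bZ[H]=\bZ[y_1^{\pm1},\dots,y_N^{\pm1}]$. Section 5 gives a morphism $\iota_L\colon(\bC^\times)^N\to\Xv$ with $\iota_L^*W=W_L$. We have to show that it is an open embedding.

Normalize $p_{I_k}=1$, and write points of $\Xv$ as $(1_k\mid x)$ with $x=(x_{ab})_{a\le k<b}$. We also list the entries as $x_1,\dots,x_N$. Put
\[
 F=\prod_ip_{I_i},\qquad\Omega=\frac{dx_1\wedge\dots\wedge dx_N}F .
\]
By \eqref{eq:dual}, the Jacobian determinant of $\iota_L$ is a unit of $\bZ[H]$. Hence $\iota_L$ is \'etale, and we regard $\bC(y)$ as a finite extension of $\bC(x)$. Since $F$ is also a unit of $\bZ[H]$, we have $\Omega=\pm y^\gamma\bigwedge d\log y_j$ for some $\gamma$.

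Let $\Delta_{ab}$ be the largest minor of $x$ with consecutive rows and columns and upper right corner $(a,b)$. It involves only the $x_{a'b'}$ with $a'\ge a$ and $b'\le b$. Moreover $\partial\Delta_{ab}/\partial x_{ab}=\pm\Delta_{a+1,b-1}$, an empty minor being $1$. Up to sign, the $p_{I_i}$ with $i\ne k$ are the $\Delta_{ab}$ with $a=1$ or $b=n$. The Jacobian matrix of the $\Delta_{ab}$ is triangular, and we obtain
\begin{equation}\label{eq:log}
 \Omega=\pm\bigwedge d\log\Delta_{ab}.
\end{equation}
The anti-diagonals of the minors $p_{I_i}$ partition the entries of $x$. So if $x_{ab}$ is given a weight close to $-ab$, the term of highest weight in $F$ is $\pm x_1\cdots x_N$; compare \cite{Knu}.

We call real weights on $N$ variables \emph{generic} if they are linearly independent over $\bQ$. They define a degree function on rational functions, the negative of a monomial valuation. It extends to the algebraically closed field of Hahn series with exponents in $\bQ^N$. If $\psi_1,\dots,\psi_N$ are non-zero Hahn series in $x$ with leading exponents $e_1,\dots,e_N$, termwise differentiation gives
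\begin{equation}\label{eq:hahn}
 \bigwedge d\log\psi_j=\bigl(\det(e_1,\dots,e_N)+\text{terms of negative degree}\bigr)\bigwedge d\log x_j .
\end{equation}
Apply this to \eqref{eq:log}, in the variables $y$. It shows that $y^\gamma$ has non-positive degree for all generic weights. Hence $\gamma=0$, that is,
\begin{equation}\label{eq:volume}
 \Omega=\pm\bigwedge d\log y_j .
\end{equation}

\begin{lemma}\label{lm:valuation}
Let $\bC(x)\subset\bC(y)$ be a finite extension of rational function fields in $N$ variables. Let $\deg$ be an extension to $\bC(y)$ of the degree function of generic weights on $x$. Assume that $\bigwedge d\log y_j=(\pm1+\rho)\bigwedge d\log x_j$ with $\deg\rho<0$. Then $\deg$ is the degree function of generic weights on $y$, and the two fields have the same value group.
\end{lemma}

\begin{proof}
The extension $\deg$ is induced by an embedding of $\bC(y)$ into the Hahn series in $x$. By \eqref{eq:hahn}, the leading exponents of the $y_j$ have determinant $\pm1$. So the numbers $\deg y_j$ are linearly independent over $\bQ$, and distinct monomials in $y$ have distinct degrees. This proves the first claim. The value group $\sum\bZ\deg y_j$ contains $\sum\bZ\deg x_j$, and the determinant shows that the index is one.
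\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Choose generic weights $w_j$ on the $x_j$ for which the leading term of $F$ is $\pm x_1\cdots x_N$. By \eqref{eq:volume}, Lemma \ref{lm:valuation} applies to every extension of the degree function to $\bC(y)$. Each extension is thus given by an injective homomorphism $\theta\colon H\to\bR$, and has ramification index and residue degree one. The residue characteristic is zero, so there is no defect, and the number of extensions is $[\bC(y):\bC(x)]$.

Let $\theta$ and $\theta'$ be two extensions. Let $\gamma_j\in H$ be the leading exponent of the Laurent polynomial $x_j$ with respect to $\theta$. Then
\[
 \theta(\gamma_j)=w_j,\qquad\theta'(\gamma_j)\le w_j ,
\]
and the $\gamma_j$ are a basis of $H\otimes\bQ$. Now $F=\pm y^{\gamma_0}$ is a monomial, and $\theta(\gamma_0)=\theta'(\gamma_0)=\sum w_j$. The injectivity of $\theta$ gives $\gamma_0=\sum\gamma_j$. So all the inequalities above are equalities, and $\theta'=\theta$.

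Hence $\iota_L$ is birational. Being \'etale, it is an open embedding by Zariski's main theorem.
\end{proof}

\section{Cluster algebras}

The ring $\bC[\Xv]$ is a cluster algebra with invertible frozen variables \cite{Sco}. The $\Delta_{ab}$ form an initial seed up to signs, and its extended exchange matrix has full rank. A mutation changes the wedge product of the logarithmic differentials only by a sign, so \eqref{eq:log} holds for the variables of every seed. We use the following known facts.
\begin{itemize}
\item Every element of $\bC[\Xv]$ is a Laurent polynomial in each seed.
\item In the initial seed, a cluster monomial is a Laurent monomial times a polynomial with constant term $1$ in the exchange ratios. The mutable part of the exponent of this Laurent monomial is the $g$-vector \cite{FZ,DWZ}.
\item If $(k-2)(n-k-2)\le4$, the quiver has finite type or type $E_7^{(1,1)}$ or $E_8^{(1,1)}$. The union of the cones spanned by the $g$-vectors of the seeds is then dense \cite[Corollary 1.2]{PY}.
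\end{itemize}

\begin{proof}[Proof of Corollary \ref{cr:cluster}]
Let $T$ be the image of $\iota_L$. The ring $\bC[\Xv]$ is factorial and $T$ is affine, so $T=\{f\ne0\}$ for some $f\in\bC[\Xv]$. Then $f$ is a monomial in $y$, and every $y^\gamma$ becomes regular on $\Xv$ after multiplication by a power of $f$. Hence the monoid
\[
 H^+=\{\gamma\in H\mid y^\gamma\in\bC[\Xv]\}
\]
spans a cone with non-empty interior.

By \eqref{eq:volume} and Lemma \ref{lm:valuation}, the degree function of generic weights on any seed is also that of generic weights on $y$. Choose generic weights on the initial seed for which all exchange ratios have negative degree. The common value group identifies the exponent lattice of this seed with $H$, compatibly with leading exponents. The leading exponent of a cluster monomial has the $g$-vector as its mutable part. Its frozen part can be changed at will by multiplying by frozen variables. By density, there are a seed and a cluster monomial $\chi$ involving all mutable variables of this seed, whose leading exponent $\gamma$ lies in $H^+$.

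The monomial $y^\gamma$ occurs in the expansion of $\chi$ in $y$. So $\deg y^\gamma\le\deg\chi$ for all generic weights on $y$, and hence for all generic weights on the seed of $\chi$. In this seed $y^\gamma$ is a Laurent polynomial and $\chi$ is a monomial. It follows that $y^\gamma$ is a scalar multiple of $\chi$. All variables of the seed are therefore units on $T$, that is, monomials in $y$. They generate the function field, so $T$ is the torus of this seed. For $k=2$, the seeds correspond bijectively to triangulations.

It remains to realize a given triangulation $\Gamma$. We use the toric degeneration of \cite[Section 4]{NU2}. Its general fiber is the image of $X$ under a rescaling of the Pl\"ucker coordinates, so it is the pair $(X,D)$ with another K\"ahler form. The toric prime divisors of the central fiber $X_\Gamma$ correspond to the triangle inequalities, that is, to the corners of the triangles of $\Gamma$. On $X_\Gamma$, the coordinate $P_{ab}$ is a torus eigenvector whose weight is given by the path between the leaves $a$ and $b$ of the dual tree. Evaluating the triangle inequalities on this weight shows that its divisor is the sum of the corners cut off by the path. So $D_i$ specializes to the sum of the corners at the $i$-th vertex.

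Take the torus orbit over the average of the weights of $P_{I_1},\dots,P_{I_n}$, and transport it to a nearby fiber of the degeneration. The resulting torus $L$ avoids $D$, and corresponds to a fiber of $\Psi_\Gamma$ under a symplectomorphism \cite[Section 4]{NU2}. The basic disk of a corner at the $i$-th vertex lies in the smooth locus of $X_\Gamma$. It gives a class $\beta$ with
\[
 \mu(\beta)=2,\qquad\beta\cdot D_j=\delta_{ij},\qquad\omega(\beta)=\omega(\text{line})/n.
\]
These classes and the line span $H_2(X,L;\bQ)$, so $L$ is graded and monotone.

By \cite[Theorem 8.1]{NU1}, $W_i$ has one monomial for each triangle of $\Gamma$ at the $i$-th vertex. If the image of $\iota_L$ is $U_{\Gamma'}$, then the Pl\"ucker relations give
\[
 W_i=\frac{p_{i-1,i+1}}{p_{i-1,i}}=p_{i,i+1}\sum_{\{i,a,b\}}\frac{p_{ab}}{p_{ia}p_{ib}},
\]
where the sum runs over the triangles of $\Gamma'$ at the $i$-th vertex. The numbers of triangles at the vertices determine a triangulation, as one sees by removing an ear and using induction. Hence $\Gamma'=\Gamma$.
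\end{proof}

\begin{remark}
In the Gelfand--Cetlin degeneration of $\Gr(k,n)$ \cite{NNU}, the divisor $D$ also specializes to the toric boundary. The same argument therefore gives a graded monotone torus for every $(k,n)$.
\end{remark}

\section{Wall-crossing}

Floer theory glues two charts by identifying local systems whose Floer cohomology is non-zero; see \cite{PT,HKL}. This gluing preserves every Pl\"ucker coordinate, and not only the potential function.

\begin{proposition}\label{pr:wall}
Let $L_0$ and $L_1$ be graded, and exact for a common primitive of $\omega$ on $U$. Let $\rho_0$ and $\rho_1$ be rank one local systems on them. If the Floer cohomology of $(L_0,\rho_0)$ and $(L_1,\rho_1)$ in $U$ is non-zero, then $\iota_{L_0}(\rho_0)=\iota_{L_1}(\rho_1)$.
\end{proposition}

\begin{proof}
We use the usual argument of moving a marked point across a strip. A Hamiltonian isotopy with compact support in $U$ does not change the disk counts, so we may assume that $L_0$ and $L_1$ are transverse.

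Fix $I\ne I_k$. Consider pairs $(s,u)$, where $0<s<1$ and $u\colon\bR\times[0,1]\to X$ is a Floer strip with
\[
 u(0,s)\in X_I,\qquad u\cdot D_j=m_j(I)\quad\text{for all }j.
\]
The almost complex structures are generic and standard near $D$. At the ends of the strip they agree with those defining the Floer differential. As $s\to0$ or $1$, they are obtained from the latter by gluing in the family $(J_z)$ around the marked point.

The area of $u$ is determined by its asymptotics. As in Lemma \ref{lm:compact}, a limit contains no sphere, and the component with the marked point carries all intersections with $D$. So the ends of the one-dimensional moduli spaces are of two kinds. Either a strip in $U$ breaks off, or $s$ tends to $0$ or $1$ and a disk in $\cM_I$ for $L_0$ or $L_1$ splits off. In the second case the remaining strip has index zero, because $\dim\cM_I=N$, and so it is constant.

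Counting rigid pairs thus gives a homotopy between multiplication by $\fp_I(\rho_0)$ and by $\fp_I(\rho_1)$ on the Floer complex. If the cohomology is non-zero, these numbers agree for all $I$.
\end{proof}

\end{document}
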